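\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Kloosterman sums and moments of cotangent sums]{A large sieve for Kloosterman sums and moments of cotangent sums over arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that
$$\sum_{M<m\le 2M}\max_a\Big|\sum_{n\le N}\beta_nS(a,n;m)\Big|^2\ll M^{5/2+\varepsilon}N^{1/4}\sum_{n\le N}|\beta_n|^2$$
for $N\le M^2$ and arbitrary $\beta_n$. This saves a power over the large sieve whenever $N\le M^{2-\eta}$, a range that is best possible. We also obtain a power saving for balanced bilinear forms with Kloosterman fractions whose numerators depend arbitrarily on the modulus. It follows that for almost all $b\asymp B$ the cotangent sums $c_0(r/b)$ keep their moments and their limit law when $r/b$ is confined to any union of $B^{2-\eta}$ intervals of fixed total length. The exponent $2$ is sharp.\\ \\
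\textbf{Key words:} Kloosterman sums; large sieve; Kloosterman fractions; cotangent sums; moments.\\
\textbf{2020 Mathematics Subject Classification:} 11L05; 11N35; 11L03.
\end{abstract}

\maketitle

\section{Introduction}
The cotangent sums
$$c_0\left(\frac rb\right)=-\sum_{m=1}^{b-1}\frac mb\cot\left(\frac{\pi mr}{b}\right),\qquad (r,b)=1,$$
enter the Nyman--Beurling criterion for the Riemann Hypothesis through Vasyunin's formula. H. Maier and M. Th. Rassias \cite{mr} and S. Bettin \cite{bettin} showed that, as $r/b$ runs through a fixed interval and $b\to\infty$, the $k$-th moment of $c_0(r/b)/b$ tends to
$$\mu_k=\int_0^1\left(\frac{g(x)}{\pi}\right)^kdx,\qquad\text{where}\quad g(x)=\sum_{l\ge1}\frac{1-2\{lx\}}{l}.$$
Maier and Rassias \cite{order} proved that $\mu_{2k}\asymp(2k)!/\pi^{2k}$, so these moments determine the limit law.

The value $c_0(r/b)/b$ is governed by $\bar r/b$, where $r\bar r\equiv1\pmod b$. These results therefore express the independence of $r/b$ and $\bar r/b$, and one may ask how far this independence goes. Can the interval be replaced by an arbitrary union of $J$ intervals? For an individual $b$ this fails once $J\ge b$. For almost all $b\asymp B$ the only evident obstruction is at $J\asymp B^2$. We shall show that there is no other.

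The question leads to the Kloosterman sums
$$S(a,n;m)=\sums_{x\bmod m}e\left(\frac{a\bar x+nx}{m}\right),\qquad e(y)=e^{2\pi iy},$$
with arbitrary weights on both $n$ and $m$. We write $m\sim M$ for $M<m\le2M$, and $\|\beta\|$ for the $\ell^2$-norm. Weil's bound and the large sieve give
$$\sum_{m\sim M}\max_{(a,m)=1}\Big|\sum_{n\le N}\beta_nS(a,n;m)\Big|^2\ll M^{1+\varepsilon}\min(MN,\,M^2+N)\|\beta\|^2.$$
At the critical length $N=M$ neither bound detects any cancellation among the Kloosterman sums. The spectral estimates of J.-M. Deshouillers and H. Iwaniec \cite{di} need a smooth weight on $m$, and they do not let $a$ vary with $m$. Our main result is the following.

\begin{theorem}\label{x:main}
Let $M\ge2$ and $1\le N\le M^2$. For all complex numbers $\beta_n$ and every $\varepsilon>0$, we have
$$\sum_{m\sim M}\max_{a\in\mathbb Z}\Big|\sum_{0<|n|\le N}\beta_nS(a,n;m)\Big|^2\ll_\varepsilon M^{5/2+\varepsilon}N^{1/4}\|\beta\|^2.$$
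\end{theorem}

This beats both classical bounds by a power for $M^{2/3+\eta}\le N\le M^{2-\eta}$. For $N=M$ it saves $m^{1/8-\varepsilon}$ in the inner sum, for any given sequence, almost all $m$ and all $a$. No saving is possible at $N=M^2$: if $p\sim M$ is prime and $N\ge2M$, then for $\beta_n=S(1,n;p)$ the term $m=p$ alone is $\gg MN\|\beta\|^2$.

If the numerator $r$ itself is confined to an arbitrary set, one meets the bilinear forms $\sum\alpha_m\beta_ne(a\bar n/m)$. For $m,n\le M$, W. Duke, J. Friedlander and H. Iwaniec \cite{dfi} saved a factor $M^{1/48-\varepsilon}$. The exponent was raised to $1/20$ by S. Bettin and V. Chandee \cite{bc}, to $1/16$ by A. Dong, N. Robles and D. Zeindler \cite{drz}, and to $1/12$ by A. Pascadi \cite{pas}. These proofs rest on additive reciprocity, and they need a numerator of restricted size that is common to all moduli. We remove both requirements, with the exponent $1/24$.

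\begin{theorem}\label{x:frac}
Let $M\ge2$ and $1\le N\le2M$. For all complex numbers $\beta_n$ and every $\varepsilon>0$, we have
$$\sum_{m\sim M}\max_{a\in\mathbb Z}\,(a,m)^{-1/4}\Big|\sum_{\substack{n\le N\\(n,m)=1}}\beta_ne\left(\frac{a\bar n}{m}\right)\Big|^2\ll_\varepsilon M^{4/3+\varepsilon}N^{7/12}\|\beta\|^2.$$
\end{theorem}

For a small fixed numerator the bounds of \cite{bc,drz,pas} remain stronger. We do not expect the exponents in either theorem to be optimal.

Both proofs begin with the amplification over residue classes introduced in \cite{dfi}. Instead of using reciprocity, we then group the off-diagonal terms by the value of their phase, so that the Cauchy--Schwarz inequality removes $a$ altogether. This is an amplified form of the familiar removal of a numerator by a fourth moment. Theorem \ref{x:main} then depends on the large sieve for rationals of M. P. Young \cite{young}, and Theorem \ref{x:frac} on results of P. Deligne \cite{del} and N. M. Katz \cite{katz}.

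For the cotangent sums we obtain the following, uniformly over all dilations of the numerator.

\begin{theorem}\label{x:mom}
Let $k\ge0$ be an integer, $B\ge2$ and $\varepsilon>0$.\\
(i) Let $E\subset[0,1)$ be a union of $J$ intervals, of total length $|E|$. Then
\begin{multline*}
\sum_{b\sim B}\max_{(t,b)=1}\Big|\sum_{\substack{r/b\in E\\(r,b)=1}}b^{-k}c_0\left(\frac{tr}{b}\right)^k-\mu_k\phi(b)|E|\Big|\\
\ll_{k,\varepsilon}B^\varepsilon\left(B^{7/4}J^{1/8}|E|^{3/8}+J\right).
\end{multline*}
(ii) There is such a set $E$, with $J\ll B^2$, for which the left-hand side with $k=1$ is $\gg B^2$.\\
(iii) For every set $\mathcal A$ of integers in $[1,2B]$, we have
$$\sum_{b\sim B}\max_{(t,b)=1}\Big|\sum_{\substack{r\in\mathcal A\\(r,b)=1}}\Big(b^{-k}c_0\left(\frac{tr}{b}\right)^k-\mu_k\Big)\Big|^2\ll_{k,\varepsilon}B^{23/12+\varepsilon}|\mathcal A|.$$
\end{theorem}

\begin{cor}\label{x:law}
Fix $\eta>0$. For each $B$ let $E=E_B\subset[0,1)$ be a non-empty union of at most $B^{2-\eta}|E|^5$ intervals. There is a set of $(1-o(1))B$ integers $b\sim B$ such that, uniformly for $b$ in this set and $(t,b)=1$, the distribution of the numbers
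$$b^{-1}c_0(tr/b),\qquad r/b\in E,\quad(r,b)=1,$$
converges weakly to that of $g/\pi$ as $B\to\infty$.
\end{cor}

\section{Proof of Theorem \ref{x:main}}
Throughout the paper, a star restricts a sum to reduced residues or to primitive characters, and $\varepsilon$ may change from line to line. The norms $\|F\|_p$ are taken on $\mathbb R/\mathbb Z$. We write $v\mid m^\infty$ if every prime factor of $v$ divides $m$. By Rankin's trick there are $O((mL)^\varepsilon)$ such $v<L$. We may assume that $N$ is an integer and that $M$ is large.

\begin{definition}\label{x:psi}
Let $\mathcal L$ be a set of primes in $(L,2L]$, none of which divides $m$, and for $\ell\in\mathcal L$ let $f_\ell$ be a function on $\mathbb Z/m\mathbb Z$. For $1\le v<L$ and $\sigma\bmod m$ we set
$$\Psi_v(\sigma)=\sum_{\substack{\ell_1,\ell_2\in\mathcal L,\ \ell_1-\ell_2=uv\\ u\ne0,\ (u,m)=1}}f_{\ell_1}(u\sigma\bar\ell_1)\,\overline{f_{\ell_2}(u\sigma\bar\ell_2)}.$$
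\end{definition}
Since $0<|u|<L$, the integer $u$ is coprime to every prime in $(L,2L]$.

\begin{lemma}\label{x:key}
For every integer $a$ we have
$$\Big|\sum_{\ell\in\mathcal L}\ \sums_{x\bmod m}f_\ell(x)e\left(\frac{a\bar x}{m}\right)\Big|^2\le m\sum_{\ell\in\mathcal L}\ \sums_{x\bmod m}|f_\ell(x)|^2+m\sum_{\substack{v<L\\v\mid m^\infty}}\ \sums_{\sigma\bmod m}|\Psi_v(\sigma)|.$$
\end{lemma}
\begin{proof}
We substitute $x=c\bar\ell$ and apply the Cauchy--Schwarz inequality to the sum over $c$. The left-hand side is at most
$$m\sum_{\ell_1,\ell_2\in\mathcal L}\ \sums_{c\bmod m}f_{\ell_1}(c\bar\ell_1)\overline{f_{\ell_2}(c\bar\ell_2)}\,e\left(\frac{a(\ell_1-\ell_2)\bar c}{m}\right).$$
The pairs with $\ell_1=\ell_2$ give the first term. Otherwise we can write uniquely $\ell_1-\ell_2=uv$ with $v\mid m^\infty$ and $(u,m)=1$. After the substitution $c=u\sigma$, these pairs contribute
$$m\sum_{v\mid m^\infty}\ \sums_{\sigma\bmod m}\Psi_v(\sigma)\,e\left(\frac{av\bar\sigma}{m}\right),$$
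and the claim follows.
\end{proof}

\begin{definition}
For a trigonometric polynomial $F$, let
$$C_m(F)=\max_{a\in\mathbb Z}\Big|\sums_{x\bmod m}F\left(\frac xm\right)e\left(\frac{a\bar x}{m}\right)\Big|.$$
For a prime $\ell$ we set
$$P_\ell F(y)=\frac1\ell\sum_{j\bmod\ell}F\left(y+\frac j\ell\right),\qquad F_\ell=F-P_\ell F.$$
\end{definition}
Thus $P_\ell F$ consists of the terms of $F$ whose frequency is divisible by $\ell$. The left-hand side in Theorem \ref{x:main} equals $\sum_{m\sim M}C_m(F)^2$ for $F(y)=\sum\beta_ne(ny)$.

\begin{lemma}\label{x:classical}
If $F$ has degree at most $2M^2$, then
$$\sum_{m\sim M}\ \sums_{x\bmod m}|F(x/m)|^p\ll M^2\|F\|_p^p\qquad(p=1,2).$$
Consequently
$$\sum_{m\sim M}C_m(F)\ll M^2\|F\|_1,\qquad\sum_{m\sim M}C_m(F)^2\ll M^3\|F\|_2^2.$$
\end{lemma}
\begin{proof}
The fractions $x/m$ are $(2M)^{-2}$-spaced. For $p=2$ the claim is the classical large sieve. For $p=1$, Gallagher's inequality bounds the sum by $4M^2\|F\|_1+\|F'\|_1$, and $\|F'\|_1\ll M^2\|F\|_1$ by Bernstein's inequality.
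\end{proof}

\begin{lemma}\label{x:young}
Let $Q,H\ge1$, and let $\alpha_{z,s}$ be complex numbers indexed by coprime positive integers $z,s$ with $zs\le H$. Then
$$\sum_{r\le Q}\ \sums_{\chi\bmod r}\Big|\sum_{z,s}\alpha_{z,s}\chi(z)\overline{\chi(s)}\Big|^2\ll(QH)^\varepsilon(Q^2+H)\|\alpha\|^2.$$
\end{lemma}
\begin{proof}
This is the large sieve for rationals of \cite{young}.
\end{proof}

\begin{lemma}\label{x:add}
Let $\alpha_{z,s}$ be indexed by coprime integers $z\ne0$, $s\ge1$ with $|z|s\le H$. Then
$$\sum_{m\le Q}\ \sums_{\sigma\bmod m}\Big|\sum_{\substack{z,s\\(s,m)=1}}\alpha_{z,s}\,e\left(\frac{\sigma z\bar s}{m}\right)\Big|^2\ll(QH)^\varepsilon(Q^2+H)\|\alpha\|^2.$$
\end{lemma}
\begin{proof}
We may assume $z>0$. We separate the terms according to $d=(z,m)$, which costs a factor $O(Q^\varepsilon)$ by the Cauchy--Schwarz inequality. Write $m=dm'$ and $z=dz'$. The condition $(s,d)=1$ holds automatically, and each reduced class modulo $m'$ comes from at most $d$ classes $\sigma$. By orthogonality, the terms belonging to $m$ and $d$ contribute at most
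$$\frac{d}{\phi(m')}\sum_{\chi\bmod m'}|\mathcal G(\bar\chi)|^2\Big|\sum_{z',s}\alpha_{dz',s}\chi(z')\overline{\chi(s)}\Big|^2,$$
where $\mathcal G$ denotes the Gauss sum.

Suppose that $\chi$ has conductor $r$, and write $m'=rw$. Then $|\mathcal G(\bar\chi)|^2\le r$, and we can replace $\chi$ by the primitive character inducing it if we impose $(z's,w)=1$. For fixed $d$ and $w$ the coefficients no longer depend on $r$. By Lemma \ref{x:young} the whole sum is
$$\ll(QH)^\varepsilon\sum_{d,w\le Q}\frac dw\left(\frac{Q^2}{d^2}+\frac Hd\right)\sum_{\substack{z,s\\d\mid z}}|\alpha_{z,s}|^2.$$
The divisor bound completes the proof.
\end{proof}

For the rest of this section we set
\[L=(M^2/N)^{1/4}.\tag{1}\]
We have to prove that $\sum C_m(F)^2\ll M^{3+\varepsilon}L^{-1}\|F\|_2^2$. In view of Lemma \ref{x:classical}, we may assume that $L\ge M^\eta$ for some fixed $\eta>0$. The letters $\ell,\ell_1,\ell_2$ denote primes in $(L,2L]$.

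\begin{lemma}\label{x:corr}
If $F$ has degree at most $2N$, then
$$\sum_{\ell_1\ne\ell_2}\int_0^1|F_{\ell_1}(\ell_2y)F_{\ell_2}(\ell_1y)|^2dy\ll M^\varepsilon\left(L^2\|F\|_2^4+L\|F\|_4^4\right).$$
\end{lemma}
\begin{proof}
Let $G=|F|^2$ and $G^{(\ell)}=2G+2P_\ell G$. Then $|F_\ell|^2\le G^{(\ell)}$, and the Fourier coefficient of $G^{(\ell)}$ at $z\ell$ is $4\widehat G(z\ell)$. Since $\ell_1$ and $\ell_2$ are coprime, the integral is at most
$$\int_0^1G^{(\ell_1)}(\ell_2y)G^{(\ell_2)}(\ell_1y)\,dy=16\sum_{z\in\mathbb Z}\widehat G(z\ell_1)\overline{\widehat G(z\ell_2)}.$$
We sum over $\ell_1,\ell_2$. The term $z=0$ gives $O(L^2\|F\|_2^4)$. By the Cauchy--Schwarz inequality the other terms give
$$\ll L\sum_\ell\sum_{z\ne0}|\widehat G(z\ell)|^2\ll L(\log M)\|G\|_2^2,$$
because a non-zero frequency of $G$ has $O(\log M)$ prime factors.
\end{proof}

\begin{lemma}\label{x:mixed}
Let $F$ have degree at most $2N$ and mean zero. There are $U_m,V_m\ge0$ such that $C_m(F)^2\le U_m+V_m$ and
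$$\sum_{m\sim M}U_m\ll\frac{M^{3+\varepsilon}}{L}\|F\|_2^2,\qquad\sum_{m\sim M}V_m^2\ll\frac{M^{5+\varepsilon}}{L^2}\left(\|F\|_2^4+\frac{\|F\|_4^4}{L}\right).$$
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the set of primes in $(L,2L]$ that do not divide $m$. Then $|\mathcal L|\gg L/\log L$. Averaging the identity $F=P_\ell F+F_\ell$ over $\mathcal L$, we get
$$C_m(F)^2\le\frac{2}{|\mathcal L|}\sum_{\ell\in\mathcal L}C_m(P_\ell F)^2+\frac{2}{|\mathcal L|^2}\,C_m\Big(\sum_{\ell\in\mathcal L}F_\ell\Big)^2.$$
We apply Lemma \ref{x:key} to the last term, with $f_\ell(x)=F_\ell(x/m)$. This gives $C_m(F)^2\le U_m+V_m$, where
\begin{align*}
U_m&=\frac{2}{|\mathcal L|}\sum_{\ell\in\mathcal L}C_m(P_\ell F)^2+\frac{2m}{|\mathcal L|^2}\sum_{\ell\in\mathcal L}\ \sums_{x\bmod m}|F_\ell(x/m)|^2,\\
V_m&=\frac{2m}{|\mathcal L|^2}\sum_{\substack{v<L\\v\mid m^\infty}}\ \sums_{\sigma\bmod m}|\Psi_v(\sigma)|.
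\end{align*}
As $F$ has mean zero, we have $\sum_\ell\|P_\ell F\|_2^2\ll(\log M)\|F\|_2^2$. The bound for $\sum U_m$ therefore follows from Lemma \ref{x:classical}.

To treat $V_m$, we remove the condition $(u,m)=1$ by M\"obius inversion. Thus $\Psi_v=\sum_{d\mid m}\mu(d)\Psi_{v,d}$, where in $\Psi_{v,d}$ that condition is replaced by $d\mid u$. We apply the Cauchy--Schwarz inequality, and afterwards drop the conditions $v\mid m^\infty$ and $d\mid m$. This yields
\[\sum_{m\sim M}V_m^2\ll\frac{M^{3+\varepsilon}}{L^4}\sum_{v,d<L}\ \sum_{m\sim M}\ \sums_{\sigma\bmod m}|\Psi_{v,d}(\sigma)|^2.\tag{2}\]
For $\ell_1\ne\ell_2$ we write
$$F_{\ell_1}(\ell_2y)\overline{F_{\ell_2}(\ell_1y)}=\sum_h\gamma_{\ell_1,\ell_2}(h)e(hy).$$
Every frequency occurring here has the form $h=n_1\ell_2-n_2\ell_1$ with $\ell_i\nmid n_i$ and $|n_i|\le2N$. Hence $(h,\ell_1\ell_2)=1$ and $|h|\le8LN$. We have
$$\Psi_{v,d}(\sigma)=\sum_{\substack{\ell_1-\ell_2=uv\ne0,\ d\mid u\\(\ell_1\ell_2,m)=1}}\ \sum_h\gamma_{\ell_1,\ell_2}(h)\,e\left(\frac{\sigma uh\,\overline{\ell_1\ell_2}}{m}\right).$$
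The fraction $uh/(\ell_1\ell_2)$ is non-zero and in lowest terms. For fixed $v$ it arises from at most two triples $(\ell_1,\ell_2,h)$. By (1), the product of its numerator and denominator is at most $32L^4N=32M^2$ in absolute value. Lemma \ref{x:add} therefore gives
\[\sum_{m\sim M}\ \sums_{\sigma\bmod m}|\Psi_{v,d}(\sigma)|^2\ll M^{2+\varepsilon}\sum_{\substack{\ell_1\ne\ell_2\\vd\mid\ell_1-\ell_2}}\|\gamma_{\ell_1,\ell_2}\|^2.\tag{3}\]
Each pair $(\ell_1,\ell_2)$ occurs for $O(M^\varepsilon)$ pairs $(v,d)$. The bound for $\sum V_m^2$ follows from (2), (3), Parseval's identity and Lemma \ref{x:corr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{x:main}]
Let $F(y)=\sum_{0<|n|\le N}\beta_ne(ny)$ and $\|F\|_2=1$. The moduli with $C_m(F)\le ML^{-1/2}$ contribute $O(M^3/L)$, and we always have $C_m(F)\ll M^2$. By dyadic summation it suffices to show that
\[\#\{m\sim M:\ C_m(F)>\lambda\}\ll\frac{M^{3+\varepsilon}}{L\lambda^2}\qquad\text{for }\lambda\ge ML^{-1/2}.\tag{4}\]
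We split $F$ at the height $T=\lambda L/M$, as in the Marcinkiewicz interpolation theorem. Note that $T^2\ge L$.

Let $K_N(y)=\sum_{|n|<N}(1-|n|/N)e(ny)$ be the Fej\'er kernel, and put $W=2K_{2N}-K_N-1$. Then $W$ has degree at most $2N$ and mean zero, $\|W\|_1\le4$, and $F*W=F$. Hence $F=F^\flat+F^\sharp$, where
$$F^\flat=(F\mathbf 1_{|F|\le T})*W,\qquad F^\sharp=(F\mathbf 1_{|F|>T})*W.$$
These polynomials have degree at most $2N$ and mean zero, and
$$\|F^\flat\|_2\ll1,\qquad\|F^\flat\|_4^4\ll T^2,\qquad\|F^\sharp\|_1\ll1/T.$$
We apply Lemma \ref{x:mixed} to $F^\flat$. If $C_m(F)>\lambda$, then $C_m(F^\sharp)>\lambda/2$, or $U_m>\lambda^2/8$, or $V_m>\lambda^2/8$. By Lemmas \ref{x:classical} and \ref{x:mixed}, the number of such $m$ is
$$\ll\frac{M^2}{T\lambda}+\frac{M^{3+\varepsilon}}{L\lambda^2}+\frac{M^{5+\varepsilon}T^2}{L^3\lambda^4}\ll\frac{M^{3+\varepsilon}}{L\lambda^2}.$$
This proves (4). Since $M^3/L=M^{5/2}N^{1/4}$, the theorem follows.
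\end{proof}

\section{Proof of Theorem \ref{x:frac}}
In this section we set
\[L=(M^2/N)^{1/6},\qquad R=LN/M.\tag{5}\]
For each $q\sim M$ we fix an integer $a_q$ at which the maximum in Theorem \ref{x:frac} is attained. We denote by $s(q)$ the product of the prime powers $p^\nu\,\|\,q$ with $\nu\ge2$.

\begin{lemma}\label{x:complete}
Let $p$ be a prime, let $c_1,\dots,c_4\in\mathbb F_p^\times$, and let $\lambda_1,\dots,\lambda_4$ be binary linear forms over $\mathbb F_p$. Suppose that each of $\lambda_1,\lambda_2$ is linearly independent of each of the other three forms. Then for every linear form $\xi$ we have
$$\sum_{\substack{x,y\bmod p\\\lambda_1\cdots\lambda_4(x,y)\ne0}}e\left(\frac1p\Big(\sum_{i=1}^4c_i\overline{\lambda_i(x,y)}+\xi(x,y)\Big)\right)\ll p.$$
\end{lemma}
\begin{proof}
We may assume $p\ge5$. We use the following consequence of the work of Deligne and Katz. If $\varphi\in\mathbb F_p(t)$ is non-constant and has degree at most $4$, then
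\[\sum_{\substack{t\bmod p\\\varphi(t)\ne0,\infty}}S(\varphi(t),1;p)\ll p.\tag{6}\]
Indeed, the Kloosterman sheaf of rank $2$ is pure of weight $1$ and has geometric monodromy group $SL_2$ (\cite{katz}, Theorems 4.1.1 and 11.1). This group is connected, so the pull-back by $\varphi$ has the same monodromy group and is geometrically irreducible. Its conductor is bounded, and (6) follows from \cite{del}.

The terms with $y=0$ contribute $O(p)$. Let $\rho=\sum c_i/\lambda_i$, which is homogeneous of degree $-1$. With $x=ty$, the remaining terms give
$$\sum_tS(\rho(t,1),\xi(t,1);p).$$
By hypothesis, $\rho$ has poles at the two distinct points $\lambda_1=0$ and $\lambda_2=0$ of the projective line. In particular it has at most three zeros. If $\xi=0$, we have Ramanujan sums, whose total is $O(p)$. If $\xi\ne0$, then $\varphi=\rho\xi$ is a rational function of degree at most $4$ which retains at least one of these poles. The values of $t$ with $\varphi(t)=0$, and those excluded from the sum, are bounded in number. The claim now follows from (6).
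\end{proof}

\begin{definition}\label{x:sys}
A \textit{system} is a tuple $\omega=(v,\ell_1,\dots,\ell_4,j_1,\dots,j_4)$ of integers, with $v\ge1$ and primes $\ell_i\in(L,2L]$, that has the following properties. The numbers
$$u_1=u_2=\frac{\ell_1-\ell_2}{v},\qquad u_3=u_4=\frac{\ell_3-\ell_4}{v}$$
are non-zero integers. With $D_{ik}=u_ij_k-u_kj_i$, we have
$$|j_1|\le5L,\qquad0<|j_1-j_2|\le2R,\qquad|j_3-j_4|\le2R,\qquad|D_{13}|\le4LR/v,$$
and
$$\Delta(\omega):=D_{12}D_{13}D_{14}D_{23}D_{24}\ne0.$$
\end{definition}

\begin{lemma}\label{x:count}
The number of systems is $O(M^\varepsilon L^5R^3)$.
\end{lemma}
\begin{proof}
There is no system unless $R\ge1/2$. Given the four primes, there are $O(M^\varepsilon)$ choices for $v$. There are then, in turn, $O(L)$ choices for $j_1$, $O(R)$ for $j_2$, $O(LR/|\ell_1-\ell_2|)$ for $j_3$ and $O(R)$ for $j_4$. We sum over the primes.
\end{proof}

\begin{lemma}\label{x:fourth}
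For $m,q\sim M$ let
$$C(m,q)=\max_{a\in\mathbb Z}\Big|\sum_{\substack{n\le N\\(n,mq)=1}}e\left(\frac{a\bar n}{m}-\frac{a_q\bar n}{q}\right)\Big|.$$
Then, with $\omega$ running over all systems,
$$\sum_{m\sim M}C(m,q)^4\ll\frac{M^{3+\varepsilon}N^2}{L^2}+\frac{M^{4+\varepsilon}}{L^4}\,s(q)\,(a_q,q)\sum_\omega(\Delta(\omega),q).$$
\end{lemma}
\begin{proof}
Let $\kappa(n)=e(-a_q\bar n/q)$ for $(n,q)=1$, and $\kappa(n)=0$ otherwise. Let $\mathcal L$ be the set of primes in $(L,2L]$ not dividing $mq$, so that $|\mathcal L|\gg L/\log L$. We apply Lemma \ref{x:key} with
$$f_\ell(x)=\sum_{\substack{n\le N\\n\equiv x\bmod m}}\kappa(n)$$
for every $\ell$. This sum has at most two terms, so $\sum_x|f_\ell(x)|^2\ll N$.

The function $\Psi_v(\sigma)$ is a sum of terms $\kappa(n_1)\overline{\kappa(n_2)}$ with $\ell_1n_1\equiv\ell_2n_2\equiv u\sigma\pmod m$. Let $\Psi'_v$ be the part with $\ell_1n_1\ne\ell_2n_2$. There are $O(LN)$ omitted quadruples $(\ell_1,\ell_2,n_1,n_2)$, since for them $\ell_2\mid n_1$. Each occurs for at most one pair $(v,\sigma)$ with $v\mid m^\infty$. By Lemma \ref{x:key}, the Cauchy--Schwarz inequality and positivity, we obtain
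\[\sum_{m\sim M}C(m,q)^4\ll\frac{M^{3+\varepsilon}N^2}{L^2}+\frac{M^{3+\varepsilon}}{L^4}\,\Sigma,\qquad\Sigma=\sum_{v<L}\sum_{m\sim M}\sum_{\sigma=1}^m|\Psi'_v(\sigma)|^2.\tag{7}\]
We open the square and use the notation $u_i$, $D_{ik}$ of Definition \ref{x:sys}. Then $\Sigma$ is the sum of $\kappa(n_1)\overline{\kappa(n_2)\kappa(n_3)}\kappa(n_4)$ over the solutions of
\[\ell_in_i=u_i\sigma+j_im\qquad(1\le i\le4)\tag{8}\]
with $1\le n_i\le N$, $j_1\ne j_2$, $j_3\ne j_4$, $\ell_i\nmid q$ and $(m,u_1u_3\ell_1\ell_2\ell_3\ell_4)=1$. From (8) we have
\[mD_{ik}=u_i\ell_kn_k-u_k\ell_in_i.\tag{9}\]
We distinguish two cases.

\textit{Case 1:} $D_{ik}=0$ for some $i\in\{1,2\}$, $k\in\{3,4\}$.\\
We choose $(v,u_k)$ in $O(L\log L)$ ways and $(\ell_i,n_1,n_2)$ in $O(LN^2)$ ways. By (9) and the divisor bound, there remain $O(M^\varepsilon)$ choices for $(u_i,\ell_k,n_k)$. All four primes are now known. The modulus $m$ divides the non-zero integer $\ell_1n_1-\ell_2n_2$. Once it is chosen, $\sigma$ is determined, and the last of the four variables $n_1,\dots,n_4$ has at most two values. These terms contribute $O(M^\varepsilon L^2N^2)$ to $\Sigma$, which is acceptable in (7).

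\textit{Case 2:} All these $D_{ik}$ are non-zero.\\
By (8), (9) and $N\le2M$, the tuple $\omega=(v,\ell_i,j_i)$ is a system. We fix it and put $\lambda_i=u_i\sigma+j_im$. The summand equals
$$\Phi(\sigma,m)=e\left(-\frac{a_q(\ell_1\bar\lambda_1-\ell_2\bar\lambda_2-\ell_3\bar\lambda_3+\ell_4\bar\lambda_4)}{q}\right),$$
where we set $\Phi=0$ unless $(\lambda_1\cdots\lambda_4,q)=1$. The function $\Phi$ has period $q$ in both variables.

The point $(\sigma,m)\in[1,2q]^2$ is subject to $O(1)$ linear inequalities, to the conditions $\ell_i\mid\lambda_i$, and to the coprimality condition on $m$. We detect the last by M\"obius inversion, and all divisibility conditions by additive characters. We detect each inequality by the Fourier integral of an interval of integers, whose $L^1$-norm is $O(\log M)$. This expresses the conditions as a superposition of linear phases of total mass $O(M^\varepsilon)$. After completing the sum in both variables, we find that the contribution of $\omega$ is
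$$\ll M^\varepsilon\max_{h_1,h_2}\Big|\sum_{x,y\bmod q}\Phi(x,y)\,e\left(\frac{h_1x+h_2y}{q}\right)\Big|.$$
We factor the complete sum by the Chinese remainder theorem. For primes $p\,\|\,q$ with $p\nmid a_q\Delta(\omega)$ we use Lemma \ref{x:complete}, and we estimate the other factors trivially. The contribution of $\omega$ is thus
$$\ll M^{1+\varepsilon}s(q)\,(a_q,q)\,(\Delta(\omega),q).$$
The lemma follows from (7).
\end{proof}

\begin{proof}[Proof of Theorem \ref{x:frac}]
We divide the moduli into $O(\log^2M)$ sets
$$\mathcal M=\{q\sim M:\ Y\le s(q)<2Y,\ Z\le(a_q,q)<2Z\}.$$
There are $O(Y^{1/2})$ square-full numbers below $2Y$, so $|\mathcal M|\ll MY^{-1/2}$. For each system we have $\sum_{q\sim M}(\Delta(\omega),q)\ll M^{1+\varepsilon}$. From Lemmas \ref{x:count} and \ref{x:fourth} and from (5), we get
$$\sum_{m,q\in\mathcal M}C(m,q)^4\ll M^\varepsilon\left(\frac{M^4N^2}{L^2}+YZM^2N^3L^4\right)\ll YZM^{10/3+\varepsilon}N^{7/3}.$$
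Let $K$ be the matrix with entries $\mathbf 1_{(n,m)=1}e(a_m\bar n/m)$, for $m\in\mathcal M$ and $n\le N$. The $(m,q)$-entry of $KK^*$ is at most $C(m,q)$ in absolute value. Hence the operator norm of $K$ satisfies
$$\|K\|^2\le\Big(\sum_{m,q\in\mathcal M}C(m,q)^2\Big)^{1/2}\le\Big(|\mathcal M|^2\sum_{m,q\in\mathcal M}C(m,q)^4\Big)^{1/4}\ll Z^{1/4}M^{4/3+\varepsilon}N^{7/12}.$$
We divide by $Z^{1/4}$ and sum over the sets $\mathcal M$.
\end{proof}

\section{Proof of Theorem \ref{x:mom}}
In this section the implied constants may depend on $k$. We write $I_b=\mathbb Z\cap(-b/2,b/2]$.

\begin{lemma}\label{x:fourier}
For $k\ge0$ and $b\ge2$ there are numbers $\Gamma_k(h)$, $h\in I_b$, such that
$$b^{-k}c_0\left(\frac rb\right)^k=\sum_{h\in I_b}\Gamma_k(h)\,e\left(\frac{h\bar r}{b}\right)\qquad\text{for }(r,b)=1,$$
and
$$\Gamma_k(h)\ll\frac{b^\varepsilon}{1+|h|},\qquad\Gamma_k(0)=\mu_k+O(b^{-1+\varepsilon}).$$
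\end{lemma}
\begin{proof}
The case $k=0$ is trivial. The function $g/\pi$ has the Fourier coefficients $\gamma(0)=0$ and $\gamma(h)=\tau(|h|)/(\pi^2ih)$, where $\tau$ is the divisor function. By the Hausdorff--Young inequality, $g\in L^p$ for all $p<\infty$. Hence the Fourier coefficients $\gamma_k$ of $(g/\pi)^k$ are the convolution powers of $\gamma$. They satisfy $\gamma_k(h)\ll(1+|h|)^{-1+\varepsilon}$ and $\gamma_k(0)=\mu_k$. It therefore suffices to find an expansion with
\[\Gamma_k(h)=\gamma_k(h)+O(b^{-1+\varepsilon})\qquad(h\in I_b).\tag{10}\]

In the definition of $c_0$ we may replace $m/b$ by
$$\frac mb-\frac12=\frac{i}{2b}\sum_{j=1}^{b-1}\cot\left(\frac{\pi j}{b}\right)e\left(\frac{jm}{b}\right),$$
because the cotangents sum to zero. The substitution $m\equiv l\bar r\pmod b$ gives the expansion for $k=1$, with
$$\Gamma_1(h)=\frac{1}{2\pi^2i}\sum_{\substack{j,l\in I_b\setminus\{0\}\\jl\equiv h\bmod b}}\theta(j)\theta(l),\qquad\theta(j)=\frac\pi b\cot\left(\frac{\pi j}{b}\right)=\frac1j+O\left(\frac{|j|}{b^2}\right).$$
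The terms with $jl=h$ give $\gamma(h)+O(b^{-1+\varepsilon})$. By the divisor bound, those with $jl=h+\nu b$, where $0<|\nu|\le b$, give $O(b^{-1+\varepsilon}/|\nu|)$. This proves (10) for $k=1$.

We define $\Gamma_{k+1}(h)$ as the sum of $\Gamma_1(j)\Gamma_k(l)$ over $j,l\in I_b$ with $j+l\equiv h\pmod b$. Assume (10) for $k$. If $j+l\ne h$, then $\max(|j|,|l|)\ge b/4$, so these terms contribute $O(b^{-1+\varepsilon})$. In the other terms we replace $\Gamma_1,\Gamma_k$ by $\gamma,\gamma_k$, and then extend the sum to all integers $j,l$ with $j+l=h$. Each step costs $O(b^{-1+\varepsilon})$. Thus (10) follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{x:mom}]
(i) Let $N_0=\lfloor B^2\rfloor$ and
$$F(y)=(\mathbf 1_E*K_{N_0})(y)=|E|+\sum_{0<|n|<N_0}\beta_ne(ny).$$
If $y$ has distance $\delta$ modulo $1$ from the nearest endpoint of $E$, then
$$|\mathbf 1_E(y)-F(y)|\ll\min\left(1,\frac1{N_0\delta}\right).$$
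The reduced fractions $r/b$ with $b\sim B$ are $(2B)^{-2}$-spaced, and $c_0(tr/b)\ll b^{1+\varepsilon}$ by Lemma \ref{x:fourier}. Replacing $\mathbf 1_E$ by $F$ therefore costs $O(JB^\varepsilon)$ in total.

By Lemma \ref{x:fourier} we have
\begin{multline*}
\sums_{r\bmod b}F\left(\frac rb\right)b^{-k}c_0\left(\frac{tr}{b}\right)^k\\
=|E|\sum_{h\in I_b}\Gamma_k(h)S(h\bar t,0;b)+\sum_{h\in I_b}\Gamma_k(h)\sum_{0<|n|<N_0}\beta_nS(h\bar t,n;b).
\end{multline*}
Since $|S(h\bar t,0;b)|\le(h,b)$, the first term equals $|E|(\mu_k\phi(b)+O(b^\varepsilon))$, and this error is acceptable. The second term is $\ll B^\varepsilon C_b(F-|E|)$, uniformly in $t$.

We split the frequencies into blocks $N\le|n|<2N$. Parseval's identity, applied to $\mathbf 1_E(y)$ and to $\mathbf 1_E(y+1/(4N))-\mathbf 1_E(y)$, gives
$$\sum_{N\le|n|<2N}|\beta_n|^2\ll\min(|E|,J/N)\le|E|^{3/4}(J/N)^{1/4}.$$
By the Cauchy--Schwarz inequality and Theorem \ref{x:main}, each block contributes
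$$\ll B^{1/2}\cdot B^{5/4+\varepsilon}N^{1/8}\cdot|E|^{3/8}(J/N)^{1/8}=B^{7/4+\varepsilon}J^{1/8}|E|^{3/8}$$
to the sum over $b$. This proves (i).

(ii) We may assume that $B$ is large. Let $E$ be the union of the intervals of length $1/(5B^2)$ centred at those reduced fractions $r/b\in(0,1)$, $b\sim B$, for which $c_0(r/b)>0$. It contains no other reduced fraction with denominator $b\sim B$. As $c_0$ is odd and $\mu_1=0$, the left-hand side in (i) is at least
$$\frac12\sum_{b\sim B}\ \sums_{r\bmod b}b^{-1}|c_0(r/b)|.$$
By the computation of the first term above, the second and fourth moments of $c_0(r/b)/b$ over all reduced residues tend to $\mu_2>0$ and $\mu_4$. H\"older's inequality shows that the inner sum is $\gg\phi(b)$, and (ii) follows.

(iii) By Lemma \ref{x:fourier} we have $\sum_{h\ne0}|\Gamma_k(h)|(h,b)^{1/8}\ll b^\varepsilon$. Hence the sum over $r$ is
$$\ll B^\varepsilon+B^\varepsilon\max_{a\in\mathbb Z}\,(a,b)^{-1/8}\Big|\sum_{\substack{r\in\mathcal A\\(r,b)=1}}e\left(\frac{a\bar r}{b}\right)\Big|,$$
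uniformly in $t$. We apply Theorem \ref{x:frac} with $M=B$ and $N=2B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{x:law}]
For $J\le B^{2-\eta}|E|^5$, the bound in Theorem \ref{x:mom} (i) is $O(B^{2-\eta/8+\varepsilon}|E|)$. Fix $K$. For all but $O_K(B^{1-\eta/20})$ integers $b\sim B$, it follows that
$$\max_{(t,b)=1}\Big|\frac{1}{\phi(b)|E|}\sum_{\substack{r/b\in E\\(r,b)=1}}b^{-k}c_0\left(\frac{tr}{b}\right)^k-\mu_k\Big|\le B^{-\eta/20}\qquad(0\le k\le K).$$
We let $K$ tend to infinity with $B$ so slowly that the exceptional set has $o(B)$ elements. The case $k=0$ shows that the number of terms is $(1+o(1))\phi(b)|E|$. Thus all moments converge along any sequence of pairs $(b,t)$ with $b$ not exceptional.

By Theorem 1.1 of \cite{order} we have $\mu_{2k}\ll(2k)!/\pi^{2k}$, uniformly in $k$. The law of $g/\pi$ is therefore determined by its moments, and the method of moments (\cite{billi}, Theorems 30.1 and 30.2) completes the proof.
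\end{proof}

\begin{thebibliography}{99}
\bibitem{bettin} S. Bettin, \textit{On the distribution of a cotangent sum}, Int. Math. Res. Not. (2015), no. 21, 11419--11432.
\bibitem{bc} S. Bettin and V. Chandee, \textit{Trilinear forms with Kloosterman fractions}, Adv. Math. 328 (2018), 1234--1262.
\bibitem{billi} P. Billingsley, \textit{Probability and Measure}, 3rd ed., Wiley, New York, 1995.
\bibitem{del} P. Deligne, \textit{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.
\bibitem{di} J.-M. Deshouillers and H. Iwaniec, \textit{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982), 219--288.
\bibitem{drz} A. Dong, N. Robles and D. Zeindler, \textit{Bilinear forms with Kloosterman fractions and applications}, arXiv:2601.00292.
\bibitem{dfi} W. Duke, J. Friedlander and H. Iwaniec, \textit{Bilinear forms with Kloosterman fractions}, Invent. Math. 128 (1997), 23--43.
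\bibitem{katz} N. M. Katz, \textit{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Ann. of Math. Studies 116, Princeton University Press, 1988.
\bibitem{order} H. Maier and M. Th. Rassias, \textit{The order of magnitude for moments for certain cotangent sums}, J. Math. Anal. Appl. 429 (2015), 576--590.
\bibitem{mr} H. Maier and M. Th. Rassias, \textit{Generalizations of a cotangent sum associated to the Estermann zeta function}, Commun. Contemp. Math. 18 (2016), no. 1.
\bibitem{pas} A. Pascadi, \textit{Sums of Kloosterman fractions and applications}, arXiv:2611.34917.
\bibitem{young} M. P. Young, \textit{The large sieve for self-dual Eisenstein series of varying levels}, Algebra Number Theory 19 (2025).
\end{thebibliography}

\end{document}
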